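# Neighborhoods at infinity, finite multiplicities and the Plancherel formula for all p-adic spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive $p$-adic group and $X$ a homogeneous variety on which a minimal parabolic subgroup has an open orbit. We construct neighborhoods at infinity and asymptotics maps for $X$, and prove that $C^\infty(X)$ has finite multiplicities. We then give an exact Plancherel formula for $L^2(X)$ in terms of the discrete spectra of its boundary degenerations. The group need not be split, the variety need not be symmetric or wavefront, and no conjecture is assumed.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$ and uniformizer $\varpi$. Bold letters denote $F$-varieties and ordinary letters their $F$-points. Let $\mathbf G$ be connected and reductive. The variety $\mathbf X=\mathbf H\backslash\mathbf G$ is *$F$-spherical* if a minimal parabolic $F$-subgroup $\mathbf P_0$ has an open orbit on it. This class contains all homogeneous spherical varieties with a rational point, and in particular all symmetric spaces.

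### Previous results

The general theory was known for two classes.

* Sakellaridis and Venkatesh [SV] treat **wavefront varieties of split groups**. They construct asymptotics maps and prove finite multiplicity. Their Plancherel formula also assumes their Discrete Series Conjecture and a "generic injectivity" condition.
* Delorme [D1, D2] treats **symmetric spaces** of arbitrary reductive groups, unconditionally. In [D2] he asks about spherical varieties of general reductive groups.

Beyond these classes, the general results I know are conditional. Finite multiplicity is stated as a conjecture or expectation in [Y] and [BP]. It implies finite generation over the Hecke algebra [AAG], and Yom Din [Y] uses it to construct asymptotics maps. For split groups, Beuzart-Plessis [BP] removes the wavefront hypothesis from the smooth and $L^2$ asymptotics, provided that the action of the center of the variety satisfies a finiteness condition. He derives that condition from a conjecture on supercuspidal representations.

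### New results

Let $\mathbf X$ be any $F$-spherical homogeneous variety. Fix a compactification as in Lemma 3.1, with boundary divisors $D_i$, $i\in\Delta$.

For $I\subset\Delta$, the *boundary degeneration* $X_I$ is the open part of the normal bundle to the stratum indexed by $I$. It carries commuting actions of $G$ and $A_I=(F^\times)^I$, and $X_\emptyset=X$. For a wonderful compactification these are the spaces $X_\Theta$ of [SV]. Section 3 equips them with measures and with integer-valued functions $N_i$ that measure closeness to $D_i$.

Fix $s\in\mathbb R$ and let $\mathcal S(X_I)$ be the space of locally constant, compactly supported $s$-densities. The values $s=0,\frac12,1$ give functions, half-densities and measures. For a compact open subgroup $J$, let $\mathfrak Z$ be the center of the Hecke algebra $\mathcal H(G,J)$.

**Theorem A (neighborhoods at infinity and finiteness).**

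1. For every small $J$ and every large $m$, there are volume-preserving bijections
$$\exp_I:\{y\in X_I/J: N_i(y)\ge m\ \forall i\in I\}\longrightarrow\{x\in X/J: N_i(x)\ge m\ \forall i\in I\}.$$
2. There is a unique $G$-map $e_I:\mathcal S(X_I)\to\mathcal S(X)$ such that, for every small $J$ and for $m$ large enough, $e_I$ is given by $\exp_I$ on the $J$-invariant elements supported in the domain of $\exp_I$.
3. Each $\mathcal S(X_I)^J$ is a finitely generated $\mathfrak Z$-module. There is a constant $C_J$ such that
$$\dim\operatorname{Hom}_G(\pi,C^\infty(X))\le C_J$$
for all irreducible smooth $\pi$ with $\pi^J\neq0$. In particular, $\operatorname{Hom}_H(\pi,\mathbb C)$ is finite-dimensional for every irreducible smooth $\pi$.

For $s=1$, the transpose of $e_I$ is the constant term map $C^\infty(X)\to C^\infty(X_I)$.

Let $L_I=L^2(X_I)^J$, formed with half-densities. The action of $\varpi^{\mathbb Z^I}\subset A_I$ gives $L_I=\int^\oplus_{\mathbb T^I}L_I(\chi)\,d\chi$, where $\mathbb T$ is the unit circle. Let $L_I(\chi)_{\rm disc}$ be the closed span of the $\mathfrak Z$-eigenvectors in $L_I(\chi)$. Then $L_{I,\rm disc}=\int^\oplus L_I(\chi)_{\rm disc}\,d\chi$ is the discrete spectrum of $X_I$ modulo $A_I$. Write $\chi_i=e^{-\mathrm i\theta_i}$.

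**Theorem B (Plancherel formula).** Let $J$ be small.

1. The dimension of $L_I(\chi)_{\rm disc}$ is bounded independently of $\chi$. Off a closed null set, its $\mathfrak Z$-eigencharacters are locally analytic functions of $\chi$.
2. There are bounded Hecke-equivariant maps $\iota_I:L_I\to L^2(X)^J$ with the following property. Let $z\in\mathfrak Z$ be self-adjoint and generic in the sense of §5.2. Let $\Pi_I^+$ be the projection onto the part $L_I^+$ of $L_{I,\rm disc}$ where the eigenvalue of $z$ satisfies $\partial z/\partial\theta_i>0$ for all $i\in I$. Then
$$\sum_I\iota_I:\ \bigoplus_{I\subset\Delta}L_I^+\longrightarrow L^2(X)^J$$
is a unitary isomorphism. In particular, $\|g\|^2=\sum_I\|\Pi_I^+\iota_I^*g\|^2$.
3. Each $L_{I,\rm disc}$ is a countable orthogonal sum of Hecke-stable subspaces on which $\iota_I$ is isometric.

Summing over Bernstein blocks gives a unitary $G$-isomorphism $L^2(X)\simeq\bigoplus_IL^2(X_I)^+_{\rm disc}$. The choice of $z$ removes the redundancy among the discrete spectra. In [SV] and [D2] this is done by taking Weyl group invariants.

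Both theorems rest on the following result, in which the subgroup is arbitrary. We write $\operatorname{ind}$ for smooth compact induction and $V_{\mathfrak c}$ for the component of $V$ in a Bernstein block $\mathfrak c$.

**Theorem C (twisting).** Let $\mathbf H\subset\mathbf G$ be any $F$-subgroup. Let $\alpha:\mathbf H\to\mathbf G_m$ be an $F$-character that pairs trivially with every $F$-cocharacter of $\mathbf H$ central in $\mathbf G$. Let $\omega$ be a smooth character of $F^\times$ that is trivial on roots of unity. Then, for every cuspidal block $\mathfrak c$ of $G$ and every smooth representation $W$ of $H$,
$$(\operatorname{ind}_H^GW)_{\mathfrak c}\ne0\quad\Longrightarrow\quad\big(\operatorname{ind}_H^G(W\otimes\omega\circ\alpha)\big)_{\mathfrak c}\neq0 .$$

**Scope.** Unlike [D2], we require characteristic zero. We bypass the Discrete Series Conjecture rather than prove it. We do not construct scattering operators indexed by the little Weyl group, express $\iota_I$ by Eisenstein integrals, or treat Whittaker-type line bundles.

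**Methods.** The deformation $S+tZ$ in §2 comes from Gomez, Gourevitch and Sahi [GGS]. Exponential maps modulo $J$ come from [SV], as does Bernstein's construction of $\iota_I$ from unitary exponents. The use of finite presentation in §4 follows Bezrukavnikov and Kazhdan [BK]. The role of finiteness over the Bernstein center is emphasized in [BP].

## 2. Proof of Theorem C

Fix $\mathfrak c$ and $\omega$. Call $W$ *visible* if $(\operatorname{ind}_H^GW)_{\mathfrak c}\neq0$. Call a triple $(\mathbf H,\alpha,W)$ as in the theorem *bad* if $W$ is visible and $W\otimes\omega\circ\alpha$ is not.

### 2.1. Four observations

**(a)** *Badness is unchanged by induction to a larger subgroup to which $\alpha$ extends.* This is induction in stages. We will only pass to subgroups, or enlarge the unipotent radical while keeping a Levi subgroup fixed. Both operations preserve the hypothesis on $\alpha$, since central cocharacters lie in every Levi subgroup.

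**(b)** *A bad representation has a bad irreducible subquotient.* Take $0\neq\phi\in(\operatorname{ind}W)_{\mathfrak c}$. Its values generate a finitely generated submodule of $W$, which has an irreducible quotient $W'$. The image of $\phi$ in $\operatorname{ind}W'$ is nonzero, so $W'$ is visible. Its twist is invisible by exactness.

**(c)** *If $H$ contains the unipotent radical $U$ of a proper parabolic subgroup, and $U$ acts trivially on $W$, then $W$ is invisible.* Evaluation at $1$ is $U$-invariant, so it vanishes on $(\operatorname{ind}W)_{\mathfrak c}$. That space is $G$-stable, so it is zero.

**(d)** *Let $\mathbf U_2\subset\mathbf U_1$ be normal unipotent subgroups of $\mathbf H$ with commutative quotient. If $W$ is irreducible and trivial on $U_2$, then*
$$W\simeq\operatorname{ind}_{H_\eta}^HW_{U_1,\eta}$$
*for some character $\eta$ of $U_1/U_2$. Here $H_\eta$ is the stabilizer and $W_{U_1,\eta}$ is the space of twisted coinvariants.*

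Indeed, $W$ is the space of compactly supported sections of an equivariant sheaf on the dual of $U_1/U_2$. By irreducibility, an invariant open set containing one point with nonzero stalk contains all such points. Orbits are locally closed, so these points form one orbit. The assertion is then the description of equivariant sheaves on an orbit [BZ, §§1–2].

### 2.2. A minimal counterexample

Suppose that bad triples exist. Let $r$ be the least dimension of a Levi subgroup of $\mathbf H$ among all bad triples. Levi subgroups, possibly disconnected, exist by Mostow's theorem.

Call $S\in[\mathfrak g,\mathfrak g]$ *rational* if $\operatorname{ad}S$ is diagonalizable with rational eigenvalues. Write $\mathfrak g^S_k$ for its eigenspaces, and $U^S_{>k}$, $U^S_{\ge k}$ for the corresponding unipotent groups. If $S\ne0$, then $U^S_{>0}$ is the unipotent radical of a proper parabolic subgroup.

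Fix a nontrivial character $\psi$ of $F$. Through the Killing form, each $f\in\mathfrak g^S_{-2}$ defines a character $\psi_f(\exp x)=\psi(\langle f,x\rangle)$ of $U^S_{\ge2}/U^S_{>2}$. All characters of this quotient arise in this way.

Let $\mathbf R$ be a Levi subgroup in a bad triple. Since $\omega\circ\alpha\neq1$, the character $\alpha$ has infinite image. It therefore pairs nontrivially with a geometric cocharacter of the center of $\mathbf R^\circ$. Sum the conjugates of this cocharacter under the Galois group and $\mathbf R/\mathbf R^\circ$. We obtain an $F$-cocharacter $\lambda$, central in $\mathbf R$, with $\langle\alpha,\lambda\rangle\neq0$.

By hypothesis $\lambda$ is not central in $\mathbf G$. The projection of $d\lambda(1)$ to $[\mathfrak g,\mathfrak g]$ is therefore a nonzero rational element $Z_R$. It is fixed by $\mathbf R$ and commutes with $\mathfrak g^{\mathbf R}$.

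Define a *datum* $(\mathbf R,S,f,W)$, with $\alpha$ understood, by these conditions:

* $\mathbf R$ is reductive of dimension $r$, and fixes the rational element $S$ and the element $0\neq f\in\mathfrak g^S_{-2}$;
* $W$ is a bad representation of $R\,U^S_{>0}$ on which $U^S_{\ge2}$ acts by $\psi_f$.

*Data exist.* Start with a bad triple whose Levi subgroup $\mathbf R$ has dimension $r$. There is a nonzero rational $\mathbf R$-fixed element $S$ with $H\subset R\,U^S_{>0}$. If $\mathbf H=\mathbf R$, take $S=Z_R$. Otherwise, the Borel–Tits theorem [BT] gives a parabolic $F$-subgroup containing $\mathbf H$ whose unipotent radical contains that of $\mathbf H$. Put $\mathbf R$ in a Levi factor of this parabolic, and take for $S$ a central element of its Lie algebra that defines the parabolic.

By (a) and (b), $R\,U^S_{>0}$ has a bad irreducible representation. By (c), $U^S_{>0}$ acts nontrivially on it. Rescale $S$ so that $U^S_{>2}$ acts trivially and $U^S_{\ge2}$ does not. By (d), we get a bad representation of $R_fU^S_{>0}$ on which $U^S_{\geq 2}$ acts by $\psi_f$, with $f\neq0$. Minimality of $r$ forces $\mathbf R_f$ to be open in $\mathbf R$. This is a datum.

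### 2.3. Deforming the datum

Choose a datum with $\dim\mathbf Gf$ maximal. The graded Jacobson–Morozov theorem, applied in the reductive algebra $\mathfrak g^{\mathbf R}$, gives an $\mathfrak{sl}_2$-triple $(e,h,f)$ there with $[S,h]=0$ and $[S,e]=2e$.

Put $Z=S-h$ if $S\neq h$, and $Z=Z_R$ otherwise. Then $Z$ is nonzero, rational and $\mathbf R$-fixed, and it commutes with the triple. For rational $t\geq0$ put
$$S_t=S+tZ=h+(c+t)Z,\qquad\text{where }c=1\text{ or }c=0\text{ respectively}.$$

**Claim.** For every rational $t\ge0$ there is a datum $(\mathbf R',S_t,f,W')$ with $\mathbf R'$ open in $\mathbf R$.

The groups $U^{S_t}_{>0}$ and $U^{S_t}_{\ge2}$ are constant between finitely many rational values of $t$. It is enough to pass from $t$ to $t+\varepsilon$, and from $t-\varepsilon$ to $t$, for small $\varepsilon>0$. Write $\mathfrak g_{k,b}$ for the space of $S_t$-weight $k$ and $Z$-weight $b$.

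*From $t$ to $t+\varepsilon$.* We have $U^{S_t}_{>0}\subset U^{S_{t+\varepsilon}}_{>0}$ and $U^{S_{t+\varepsilon}}_{\ge2}\subset U^{S_t}_{\ge2}$. Induce $W'$ to $R'U^{S_{t+\varepsilon}}_{>0}$. This group normalizes $U^{S_{t+\varepsilon}}_{\ge2}$ and fixes its character $\psi_f$. So the induced representation gives a datum.

*From $t-\varepsilon$ to $t>0$.* Here
$$U^{S_{t-\varepsilon}}_{>0}=E\ltimes U^{S_t}_{>0},\qquad E=\exp\mathfrak g_{0,<0},\qquad \operatorname{Lie}U^{S_{t-\varepsilon}}_{\ge2}=\mathfrak g^{S_t}_{>2}\oplus\mathfrak g_{2,\le0}.$$
By (b) we may take $W'$ irreducible. Apply (d) to $U^{S_t}_{>2}\subset U^{S_t}_{\ge2}$. The resulting character $\psi_{f'}$ agrees with $\psi_f$ on $\mathfrak g_{2,\le0}$. Hence $f'\in f+\mathfrak g_{-2,<0}$.

Let $\mathfrak g^e$ be the centralizer of $e$, and put $\mathcal T=f+(\mathfrak g^e\cap\mathfrak g_{-2,<0})$. We show that the action map
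$$\mathbf E\times\mathcal T\longrightarrow f+\mathfrak g_{-2,<0}\tag{2.1}$$
is an isomorphism of varieties.

For $b<0$, the space $\mathfrak g_{0,b}$ is the $h$-weight space of weight $-(c+t)b>0$ in the $\mathfrak{sl}_2$-module $\mathfrak g^Z_b$. So $\operatorname{ad}f:\mathfrak g_{0,b}\to\mathfrak g_{-2,b}$ is injective, and $\mathfrak g^e\cap\mathfrak g_{-2,b}$ is a complement to its image. The weight-$b$ component of $\operatorname{Ad}(\exp x)(f+y)$ is $[x_b,f]+y_b$ plus a polynomial in the components of $x,y$ of weights strictly between $b$ and $0$. Thus (2.1) can be inverted one weight at a time.

After conjugating by $E$ we may assume $f'\in\mathcal T$. Since $\mathcal T$ is $\mathbf R'$-stable, (2.1) shows that the stabilizer of $f'$ in $\mathbf R'\mathbf E$ is $\mathbf R'_{f'}$. Thus (d) gives a bad representation of $R'_{f'}U^{S_t}_{>0}$. By minimality of $r$, the group $\mathbf R'_{f'}$ is open in $\mathbf R'$. We have a datum with nilpotent element $f'$.

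Contracting along $Z$ shows that $f\in\overline{\mathbf Gf'}$. Maximality of $\dim \mathbf Gf$ then gives $f'\in\mathbf Gf$. The Slodowy slice $f+\mathfrak g^e$ meets $\mathbf Gf$ only at $f$. Hence $f'=f$, and the claim follows.

For large $t$ we have $U^Z_{>0}\subset U^{S_t}_{>2}$. So $U^Z_{>0}$ acts trivially on a bad representation, contradicting (c). This proves Theorem C. ∎

## 3. Neighborhoods at infinity

We use two results on spherical varieties.

* **[KZ, Cor. 1.3].** If $\mathbf P_0$ has an open orbit on an irreducible $\mathbf G$-variety $\mathbf Y$, then $Y/P_0$ is finite.
* **[KK, Prop. 3.10].** Let a minimal parabolic $F$-subgroup of a connected reductive group act on an irreducible affine variety with Zariski-dense $F$-points. Then every nonzero stable ideal contains a nonzero semi-invariant function.

**Lemma 3.1.** There is a smooth projective equivariant compactification $\overline{\mathbf X}$, with strict normal crossings boundary $D=\bigcup_{i\in\Delta}D_i$, such that $\mathfrak g\to T_x(-\log D)$ is onto for every $x\in\overline X$.

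*Proof.* Embed $\mathbf X$ equivariantly in a projective space, and take the closure of the graph of the isotropy map $x\mapsto\mathfrak g_x$ to a Grassmannian. Equivariant resolution gives a smooth projective $\overline{\mathbf X}$ with strict normal crossings boundary. The spaces $\mathfrak g/\mathfrak g_x$ extend to a quotient bundle $\mathcal Q$ of $\mathfrak g\otimes\mathcal O$. The map $\mathcal Q\to T(-\log D)$ is an isomorphism over $\mathbf X$, so its determinant vanishes exactly on a union of boundary components.

Suppose one such component $D_0$ has an $F$-point. Since $D_0$ is smooth, its $F$-points are dense. By [KZ] it has an open $\mathbf G$-orbit. The vanishing of the determinant means that the isotropy algebras of this orbit act trivially on the normal line. So $\mathcal O(-kD_0)|_{D_0}$ has a nonzero invariant rational section $\eta$ for some $k>0$.

Let $\mathcal L$ be an ample equivariant line bundle. Apply [KK] to $\mathbf G_m\times\mathbf P_0$, acting on the cone over $D_0$, and to the ideal of denominators of $\eta$ of positive degree. We get a nonzero $\mathbf P_0$-eigensection $u$ of some $\mathcal L^n|_{D_0}$, $n>0$, such that $u\eta$ is regular.

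Replace $u$ by a high power. By Serre vanishing and complete reducibility, $u$ and $u\eta$ lift to eigensections of $\mathcal L^n$ and $\mathcal L^n(-kD_0)$ with the same character. Their ratio is a $\mathbf P_0$-invariant rational function with a zero of order $k$ along $D_0$. This contradicts the existence of an open orbit. ∎

Fix any such compactification, and let $\sigma_i$ be the canonical section of $\mathcal O(D_i)$. Put
$$\mathcal X=\{(x,(w_i)_{i\in\Delta}):x\in\overline X,\ 0\neq w_i\in\mathcal O(D_i)|_x\},\qquad q(x,w)=(\sigma_i(x)/w_i)_i\in F^\Delta .$$
The torus $A=(F^\times)^\Delta$ scales the $w_i$, commutes with $G$, and has compact quotient $\overline X$. Write $a^n$ for the action of $\varpi^n$, $n\in\mathbb Z^\Delta$. Put $a_i=a^{\mathbf 1_i}$, where $\mathbf 1_i$ is the $i$-th unit vector.

The map $q$ is $G$-invariant and satisfies $q(t\xi)=t^{-1}q(\xi)$ for $t\in A$. In local coordinates its components are $x_i/w_i$ or $1/w_i$. So $q$ is a submersion, and $\ker dq$ is the pullback of $T(-\log D)$. By Lemma 3.1, $\mathfrak g$ maps onto $\ker dq$ at every point.

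Let $\epsilon_I\in F^\Delta$ have coordinates $0$ on $I$ and $1$ elsewhere. The boundary degeneration is $X_I=q^{-1}(\epsilon_I)$. The quotient $A_I\backslash X_I$ is a stratum of $\overline X$. By [KZ], $A_I\times P_0$ has finitely many orbits on $X_I$.

Choose a locally constant map $N:\mathcal X\to\mathbb Z^\Delta$ with $N(t\xi)=N(\xi)+\operatorname{val}(t)$. Choose also a positive, locally constant, $A$-invariant density $\rho$ along the fibers of $q$. By compactness of $\overline X$, every sufficiently small $J$ preserves $N$ and $\rho$. This is the meaning of "small".

We measure volumes with $\rho$ and identify $s$-densities with functions using $\rho^s$. Then $G$ acts on $C_c^\infty(\mathcal X)$ by translation times a positive cocycle. This action commutes with $A$ and with restriction to each $X_I$.

**Proof of Theorem A(1).** Call a compact open $J$-stable subset of $\mathcal X$ a *sheet* if it meets each fiber of $q$ in at most one $J$-orbit. If $\gamma$ is an analytic section of $q$ over a small ball $b$, then $\gamma(b)J$ is a sheet. It is open because $\mathfrak g$ maps onto $\ker dq$.

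The compact open set $N^{-1}(0)$ is therefore a finite disjoint union of sheets $B$. For any large $m$, we can subdivide them so that:

* each $q(B)$ is a coset of $(\varpi^m\mathfrak o)^\Delta$;
* all fibers of $B\to q(B)$ have the same volume.

The $J$-orbits in $X_I$ are exactly the nonempty sets $a^nB\cap X_I$. We label them by pairs:
$$Y_I:=X_I/J=\{(n,B):\ n\in\mathbb Z^\Delta,\ \varpi^n\epsilon_I\in q(B)\},\qquad N(n,B)=n.$$
Let $K\subset I$, and suppose $n_i\ge m$ for $i\in I\setminus K$. Then $\varpi^n\epsilon_I\equiv\varpi^n\epsilon_K$ modulo $\varpi^m$. Hence
$$\exp_{I,K}:(n,B)\longmapsto(n,B)$$
is a bijection between the parts of $Y_I$ and $Y_K$ defined by these inequalities. It preserves volumes, because the volume depends only on $B$. Put $\exp_I=\exp_{I,\emptyset}$. ∎

Increasing $m$ and subdividing the sheets only restricts these maps. We record three consequences of the construction.

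**Cells.** Let $I(B)$ be the set of $j$ such that the $j$-th factor of $q(B)$ contains $0$. For fixed $B$, the set of $n$ with $(n,B)\in Y_I$ is empty unless $I\subset I(B)$. When nonempty, it is given by
$$n_j\in\mathbb Z\ \ (j\in I),\qquad n_j\ge m\ \ (j\in I(B)\setminus I),\qquad n_j\text{ fixed and}<m\ \ (j\notin I(B)).\tag{3.1}$$

**Uniform smoothness.** Some open subgroup of $A$ preserves each of the finitely many $B$. Therefore
$$\text{an open subgroup of }A_I\text{ acts trivially on }\mathcal S(X_I)^J.\tag{3.2}$$

**Eventual equivariance.** For $\phi\in C_c^\infty(\mathcal X)^J$ there is $C$ such that
$$\exp_{I,K}\big((a^n\phi)|_{X_I}\big)=(a^n\phi)|_{X_K}\qquad\text{if }n_i\ge C\text{ for all }i\in I\setminus K.\tag{3.3}$$
Indeed, $\phi$ is a finite combination of indicators of translates of subdivided sheets, and for these (3.3) is the definition. Formula (3.3) also shows that the maps for different $J$ are compatible sufficiently far out.

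For $h\in\mathcal H(G,J)$, apply (3.3) to the finitely many functions $h1_B$. We get a constant $C_h$ such that
$$h\exp_{I,K}f=\exp_{I,K}(hf)\tag{3.4}$$
for all $f\in\mathcal S(X_I)^J$ supported where $N_i\ge C_h$ for all $i\in I\setminus K$.

## 4. Finiteness and the asymptotics maps

We use the following standard facts [Be; BDK, §2].

* The algebra $\mathfrak Z$ is finitely generated, and the Bernstein center acts on $J$-fixed vectors through $\mathfrak Z$.
* Only finitely many blocks have nonzero $J$-fixed vectors. For a given block and small $J$, every representation in the block is generated by its $J$-fixed vectors.
* Let $P=MU$ be a standard parabolic subgroup, with normalized Jacquet functor $r_P$. Let $\mathfrak c$ be a cuspidal block of $M$ inducing to the block $\mathfrak s$. The center $\mathfrak Z_{\mathfrak s}$ acts on $(r_PV)_{\mathfrak c}=(r_PV_{\mathfrak s})_{\mathfrak c}$ through a finite homomorphism $\mathfrak Z_{\mathfrak s}\to\mathfrak Z_{\mathfrak c}$. The sum of these finitely many exact functors is faithful on $\mathfrak s$.

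Put $V_I=\mathcal S(X_I)^J$.

**Proposition 4.1.** For $i\in I$, the operators $a_i^{\pm1}$ on $V_I$ are integral over $\mathfrak Z$.

*Proof.* By the facts above, it is enough to prove integrality over $\mathfrak Z_{\mathfrak c}$ on each $(r_P\mathcal S(X_I))_{\mathfrak c}$. By (3.2), applied at a sufficiently small level, a compact open subgroup $A^1\subset A_I$ acts trivially on this module.

The finitely many orbits of $A_I\times P$ on $X_I$ give a finite filtration of $r_P\mathcal S(X_I)$. Integration along $U$ identifies the piece attached to an orbit with
$$V=\operatorname{ind}_{H'}^{A_I\times M}\nu .$$
Here $\mathbf H'$ is the image of the algebraic stabilizer in $\mathbf A_I\times\mathbf M$, and $\nu$ is a positive character. The stabilizer surjects onto $H'$ on $F$-points because the kernel is unipotent. It suffices to treat each nonzero $V_{\mathfrak c}$.

Consider the $F$-cocharacters of $\mathbf H'$ that are central in $\mathbf A_I\times\mathbf M$. Let $\Xi\subset\mathbb Z^I$ be their projection to the cocharacter lattice of $\mathbf A_I$. We claim that $\Xi$ has finite index.

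If not, some nontrivial algebraic character $\alpha$ of $\mathbf A_I$ is orthogonal to $\Xi$. The group $\alpha(A^1)$ is open in $F^\times$. Choose a smooth character $\omega$ that is trivial on roots of unity and nontrivial on $\alpha(A^1)$.

The module $V$ has a nonzero component in a cuspidal block of $A_I\times M$ lying over $\mathfrak c$. The group $A^1$ acts trivially on that block. By Theorem C for $\mathbf A_I\times\mathbf M$, the module $V\otimes\omega\circ\alpha$ has a nonzero component in the same block. But $A^1$ acts on $V_{\mathfrak c}\otimes\omega\circ\alpha$ by a nontrivial character. This contradiction proves the claim.

So $H'$ contains an element $(a_i^k,b)$ with $k>0$ and $b$ central in $M$. This element acts on $V$ by a scalar. Thus $a_i^{\pm k}$ act on $V_{\mathfrak c}$ by elements of $\mathfrak Z_{\mathfrak c}$. ∎

**Proof of Theorem A(3).** Choose one monic polynomial $p(T)=\sum_{k=0}^\ell p_kT^k\in\mathfrak Z[T]$ such that $p(a_i^{\pm1})=0$ on $V_I$ whenever $i\in I\subset\Delta$. Let $\delta_y$ be the indicator of $y\in Y_I$, divided by $\operatorname{vol}(y)^{1/2}$.

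After increasing $m$, we have
$$\sum_{k=0}^\ell p_k\,\delta_{(n+k\mathbf 1_j,B)}=0\qquad\text{for all }(n,B)\in Y_I,\ j\in I(B).\tag{4.1}$$
For $j\in I$ this is the relation $p(a_j)=0$, and the relation with $-\mathbf 1_j$ holds as well. For $j\notin I$, transport the relation from $V_{I\cup\{j\}}$ using (3.4).

By (3.1) and (4.1), $V_I$ is generated over $\mathfrak Z$ by the $\delta_y$ with $y$ in the finite set
$$Q_I=\{(n,B)\in Y_I:\ m\le n_j<m+\ell\ \text{ for all }j\in I(B)\}.$$
Finite generation for arbitrary $J$ follows by averaging.

Now take $s=1$. Then $\operatorname{Hom}_G(\pi,C^\infty(X))=\operatorname{Hom}_G(\mathcal S(X),\tilde\pi)$. Any $k$ independent elements give a surjection $V_\emptyset\to(\tilde\pi^J)^k$. The algebra $\mathfrak Z$ acts on the target by a character. Hence $k\dim\pi^J\le|Q_\emptyset|$. ∎

**Proof of Theorem A(2).** Let $K\subset I$ and put $b=\prod_{i\in I\setminus K}a_i$. Since $\mathfrak Z$ is noetherian, $V_I$ has a finite presentation on the generators $\delta_y$, $y\in Q_I$. For each $k$, the elements $b^k\delta_y$ give the same presentation.

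For $k$ large, (3.4) shows that the elements $\exp_{I,K}(b^k\delta_y)$ satisfy these finitely many relations. So there is a $\mathfrak Z$-linear map $e_{I,K}:V_I\to V_K$ that agrees with $\exp_{I,K}$ on the $b^k\delta_y$. The recurrences (4.1) hold in both modules, in both directions for $j\in K$. They extend this agreement to every $\delta_{(n,B)}$ with $n_i\ge m+k$ for $i\in I\setminus K$.

Elements supported arbitrarily far out in these directions generate $V_I$. So a $\mathfrak Z$-linear map that vanishes sufficiently far out is zero. This gives uniqueness. It also shows that the maps $e_{I,K}$ are transitive, commute with $a_j$ for $j\in K$, and, by (3.4), commute with $\mathcal H(G,J)$.

By (3.3) and uniqueness, the maps for different $J$ are compatible. They therefore define $G$-maps. Put $e_I=e_{I,\emptyset}$. ∎

## 5. The Plancherel formula

Take $s=\frac12$, so that $L_I=\ell^2(Y_I)$ with orthonormal basis $(\delta_y)$. Increase $m$ so that $e_{I,K}=\exp_{I,K}$ on the whole domain of $\exp_{I,K}$.

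Let $\mathfrak z\subset\mathfrak Z$ be a finite-dimensional real space of self-adjoint elements that generates $\mathfrak Z$. The $*$-characters of $\mathfrak Z$ form a real algebraic set $\Sigma\subset\mathfrak z^*$. We view elements of $\mathfrak Z$ as functions on $\Sigma$.

### 5.1. Eigenfunctions

For $\zeta\in\Sigma$, let $E_I(\zeta)$ be the space of all functions on $Y_I$ on which $\mathfrak Z$ acts by $\zeta$. Such a function is determined by its values on $Q_I$. By finite presentation, these values are subject to finitely many linear equations whose coefficients are polynomial in $\zeta$.

For $i\in I$ put $(\tau_iu)(y)=u(a_iy)$. On $E_I(\zeta)$, the operator $\tau_i$ is killed by $p_\zeta(T)=\sum_k\zeta(p_k)T^k$.

For $K\subset I$, the adjoint of $e_{I,K}$ is a map $c_I:E_K(\zeta)\to E_I(\zeta)$. It satisfies $(c_Iu)(n,B)=u(n,B)$ whenever both sides are defined. Decompose
$$c_Iu=\sum_{\kappa\in(\mathbb C^\times)^I}u_{I,\kappa}$$
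into joint generalized eigenvectors of the $\tau_i$. There are at most $\ell^{|I|}$ nonzero terms. For $I\subset I'$, transitivity gives
$$c_{I'}u_{I,\chi}=\sum_{\kappa|_I=\chi}u_{I',\kappa}.\tag{5.1}$$
On each cell (3.1) we obtain a finite expansion
$$u(n,B)=\sum_\kappa u_{I(B),\kappa}(n,B)=\sum_\kappa P_{B,\kappa}(n)\,\kappa^n,\tag{5.2}$$
where each $P_{B,\kappa}$ is a polynomial of degree less than $\ell$ in each variable.

Let $Y_I^0=\{y\in Y_I:N_i(y)=0\ \forall i\in I\}$. The space $L_I(\chi)$ consists of the functions that satisfy $\tau_iu=\chi_iu$ and are square-summable on $Y^0_I$. Put $E_I^2(\zeta,\chi)=E_I(\zeta)\cap L_I(\chi)$.

For $u\in E_I(\zeta)$ with $\tau_iu=\chi_iu$ and $\chi\in\mathbb T^I$, we have
$$u\in L_I(\chi)\iff u_{I\cup\{j\},\kappa}=0\ \text{ whenever }j\notin I\text{ and }|\kappa_j|\ge1.\tag{5.3}$$
Indeed, square-summability forces $\tau_j^kc_{I\cup\{j\}}u\to0$ as $k\to+\infty$. The converse follows from (5.1) and (5.2).

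### 5.2. The discrete spectrum

By (5.3) and the Tarski–Seidenberg theorem, the spaces $E^2_I(\zeta,\chi)$ form a semialgebraic family. In particular,
$$\mathcal D_I=\{(\zeta,\chi):E_I^2(\zeta,\chi)\neq0\}$$
is semialgebraic. Its fibers over $\mathbb T^I$ are countable, because distinct eigenspaces in $L_I(\chi)$ are orthogonal. Being semialgebraic, the fibers are finite and of bounded size. Hence $\dim\mathcal D_I\le|I|$, and $\dim L_I(\chi)_{\rm disc}$ is bounded. The fibers over $\Sigma$ are also finite, because each $\chi_i$ is a root of $p_\zeta$.

Apply semialgebraic choice and analytic cell decomposition [BCR]. Outside a closed null set, $\mathbb T^I$ is a finite union of open cells, over each of which $\mathcal D_I$ is a finite disjoint union of graphs $\chi\mapsto\zeta(\chi)$. We call these graphs *bands*. We can arrange that on each band:

* $\zeta(\cdot)$ is an analytic immersion;
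* the distinct roots of $p_{\zeta(\chi)}$ are analytic, and each has modulus identically $<1$, identically $=1$, or identically $>1$;
* $E_I^2(\zeta(\chi),\chi)$ has a basis whose coefficients in (5.2) are analytic in $\chi$.

This proves Theorem B(1). By (5.2) and (5.3), each of these basis vectors is a smooth function of $\chi$ with values in $\ell^2(Y_I^0)$.

Call $z\in\mathfrak z$ **generic** if the following holds on every band. Whenever $\beta_1,\dots,\beta_k$ are arguments of roots of modulus one, and $k\geq0$ is less than the dimension of the band,
$$d\beta_1\wedge\dots\wedge d\beta_k\not\equiv0\quad\Longrightarrow\quad dz\wedge d\beta_1\wedge\dots\wedge d\beta_k\not\equiv0.\tag{5.4}$$
Since $\zeta(\cdot)$ is an immersion, this excludes only finitely many proper subspaces of $\mathfrak z$. Fix a generic $z$. Taking the $\beta$'s to be the arguments of the $\chi_j$, $j\ne i$, shows that $\partial z/\partial\theta_i\neq0$ almost everywhere on each band.

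### 5.3. Wave operators

Let $\mathcal J_I:L_I\to L_\emptyset$ be restriction to $\{N_i\ge m\ \forall i\in I\}$, followed by $\exp_I$.

**Lemma 5.1.** For $f\in L_{I,\rm disc}$, the limit
$$\mathcal W_If=\lim_{t\to+\infty}e^{-\mathrm itz}\mathcal J_Ie^{\mathrm itz}f$$
exists. The map $\mathcal W_I$ is a Hecke-equivariant partial isometry with initial space $L_I^+$. The images for different $I$ are orthogonal.

*Proof.* We use Cook's method. By density it is enough to treat finite sums of vectors $f=\int\varphi(\chi)u_\chi\,d\chi$. Here $u_\chi$ is a basis vector on a band, and $\varphi$ is smooth, with support in a small closed ball on which no $\partial z/\partial\theta_i$ vanishes. For $y\in Y_I^0$ and $n\in\mathbb Z^I$,
$$(e^{\mathrm itz}f)(a^ny)=\int e^{\mathrm i(tz-n\cdot\theta)}\varphi(\chi)u_\chi(y)\,d\chi .$$

Suppose $\partial z/\partial\theta_i>0$ on the support of $\varphi$, and fix $C$. For $n_i\le C$ and $t$ large, the $\theta_i$-derivative of the phase is at least a constant times $t+|n_i|$. Integrate by parts repeatedly in $\theta_i$, and use Parseval's formula in the other variables. This gives
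$$\|1_{N_i\le C}\,e^{\mathrm itz}f\|=O(t^{-2}).\tag{5.5}$$
If instead $\partial z/\partial\theta_i<0$, the same estimate holds for $N_i\ge C$. In that case $\mathcal J_Ie^{\mathrm itz}f\to0$.

Now suppose that all the derivatives are positive. For any Hecke operator $h$, (3.4) and (5.5) give
$$\|(h\mathcal J_I-\mathcal J_Ih)e^{\mathrm itz}f\|=O(t^{-2}).$$
For $h=z$, this says that $e^{-\mathrm itz}\mathcal J_Ie^{\mathrm itz}f$ has an integrable derivative, so the limit exists. For general $h$ it gives equivariance. By (5.5) the limit is isometric on the span of these vectors, which is dense in $L_I^+$.

Finally, let $j\notin I$. The norm $\|1_{N_j> C}\,e^{\mathrm itz}f\|$ does not depend on $t$, because the cutoff preserves each $L_I(\chi)$ and $e^{\mathrm itz}$ acts on $u_\chi$ by a scalar. This norm tends to $0$ as $C\to\infty$. The maps $\mathcal J_I$ preserve $N$. Comparing with (5.5) for a set $I'$ containing $j$, we see that the images of $\mathcal W_I$ and $\mathcal W_{I'}$ are orthogonal. ∎

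### 5.4. The Bernstein morphisms

Let $g\in L_\emptyset$, and let $\mu$ be its spectral measure on $\Sigma$. Identify the cyclic subspace generated by $g$ with $L^2(\mu)$, and project each $\delta_y$ onto it. This gives a measurable family of eigenfunctions $g_\zeta\in E_\emptyset(\zeta)$, nonzero almost everywhere, such that
$$(\varphi g)(y)=\int\varphi(\zeta)g_\zeta(y)\,d\mu,\qquad \int|\langle g_\zeta,f\rangle|^2d\mu\le\|f\|^2$$
for all bounded Borel functions $\varphi$ and all $f\in V_\emptyset$. Write $g_{I,\kappa}=(g_\zeta)_{I,\kappa}$.

For $f\in V_I$, and $n\in\mathbb Z^I$ with all coordinates large, we have $\|e_Ia^nf\|=\|f\|$. Hence
$$\int|\langle\tau^nc_Ig_\zeta,f\rangle|^2d\mu\le\|f\|^2.\tag{5.6}$$
Apply this to $f=\delta_y$, $y\in Q_I$, and sum over one coordinate $n_i$ with weights $n_i^{-2}$. It follows that $\tau_i^kc_Ig_\zeta=o(k)$ for almost every $\zeta$. The Jordan form then shows that, almost everywhere,
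$$g_{I,\kappa}\neq0\ \Rightarrow\ |\kappa_i|\le1\ \text{ for all }i\in I,\qquad\text{and}\qquad |\kappa_i|=1\ \Rightarrow\ \tau_ig_{I,\kappa}=\kappa_ig_{I,\kappa}.\tag{5.7}$$

Average (5.6) over the boxes $[k,2k]^I$ and let $k\to\infty$. By (5.7) and Fatou's lemma,
$$\int\sum_{\chi\in\mathbb T^I}|\langle g_{I,\chi},f\rangle|^2d\mu\le\|f\|^2.\tag{5.8}$$

Define, pointwise on $Y_I$,
$$\iota_I^*g=\int\sum_{\chi\in\mathbb T^I}g_{I,\chi}\,d\mu .$$
By (5.8) and Cauchy–Schwarz, $\|\iota_I^*g\|\le\ell^{|I|/2}\|g\|$. The measure $g_\zeta\,d\mu$ is $\Omega\mapsto1_\Omega g$, so it depends linearly and equivariantly on $g$. The maps $u\mapsto\sum_{\chi\in\mathbb T^I} u_{I,\chi}$ form a measurable family of Hecke-linear maps. Thus $\iota_I^*$ is a bounded Hecke-linear map, independent of $z$. Let $\iota_I$ be its adjoint.

We need one more consequence of (5.8). Apply it to $f=w(a)\delta_y$ for Laurent polynomials $w$. It shows that the measure
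$$\mathcal N\longmapsto\int\sum_{\chi\in\mathcal N}|g_{I,\chi}(y)|^2d\mu$$
on $\mathbb T^I$ is dominated by Haar measure. Therefore:

**(AC)** If $\mathcal N\subset\mathbb T^I$ is a null set, then for $\mu$-almost every $\zeta$ we have $g_{I,\chi}=0$ for all $\chi\in\mathcal N$.

### 5.5. Completeness

Let $\Pi_K$ be the projection of $L_K$ onto $L_{K,\rm disc}$. We prove that every $g\in L_\emptyset$ satisfies
$$g=\sum_K\mathcal W_K\Pi_K\iota_K^*g.\tag{5.9}$$

For almost every $\zeta$, choose $I$ and $\chi\in\mathbb T^I$ with $g_{I,\chi}\neq0$ and with $r=|I|$ maximal. The empty set is allowed, so such a choice exists. By (5.3), (5.7) and maximality,
$$g_{K,\chi'}\in E_K^2(\zeta,\chi')\qquad\text{whenever }|K|=r\text{ and }\chi'\in\mathbb T^K.\tag{5.10}$$
By (AC), we may assume that $(\zeta,\chi)$ lies on a band, and outside the zero sets of those forms in (5.4) that are not identically zero.

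By regularity of $\mu$ and (AC), $\Sigma$ is, up to a null set, a countable disjoint union of compact sets $\Omega$ of positive measure with these properties:

* $r$ is constant on $\Omega$, and $\Omega$ lies in the embedded image of a small ball in one $r$-dimensional band;
* $\mu|_\Omega$ has bounded density with respect to $d\chi$;
* on the ball, every list of functions in (5.4) whose wedge product is not identically zero is part of a coordinate system;
* each component $g_{K,\kappa}$, labelled by the analytic roots on the band, has bounded values on $Q_K$, and is either identically zero or nowhere zero on $\Omega$.

Both sides of (5.9) are continuous and linear in $g$. So we may assume $g=1_\Omega g$ for one such set. On each of the finitely many cells of $Y_\emptyset$, (5.2) gives
$$(e^{\mathrm itz}g)(n,B)=\sum_\kappa\int_\Omega e^{\mathrm itz}P_{B,\kappa}(n)\,\kappa^n\,d\mu.\tag{5.11}$$

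Consider a nonzero term, and put $K=\{j\in I(B):|\kappa_j|=1\}$. By (5.7), $P_{B,\kappa}$ does not depend on the $n_j$ with $j\in K$, and the other $\kappa_j$ have modulus less than $1$. By (5.1), $g_{K,\kappa|_K}\neq0$, so $|K|\le r$.

Let $\beta=(\beta_j)_{j\in K}$ be the arguments of $\kappa|_K$. If $\bigwedge_{j\in K} d\beta_j$ vanished identically on the band, then $\kappa|_K$ would have null image by Sard's theorem, contradicting (AC). So $\beta$ is part of a coordinate system on the ball.

*Terms with $|K|<r$.* By (5.4) there are coordinates $(\beta,z,w)$ on the ball. Fix $n''=(n_j)_{j\in I(B)\setminus K}$. As a function of $(n_j)_{j\in K}$, the term is a sequence of Fourier coefficients of
$$\beta\longmapsto\int e^{\mathrm itz}\,b_{n''}(\beta,z,w)\,dz\,dw .$$
The functions $b_{n''}$ are measurable and supported in a fixed compact set. They satisfy $|b_{n''}|\le C\varepsilon^{|n''|}$ for some $\varepsilon<1$. By the Riemann–Lebesgue lemma, Parseval's formula and dominated convergence, the term tends to $0$ in $\ell^2$ of the cell as $t\to\infty$.

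*Terms with $|K|=r$.* By (5.1) and maximality of $r$, the terms with a given $K$, taken over all cells, add up to
$$\mathcal J_K\iota_K^*e^{\mathrm itz}g=\mathcal J_Ke^{\mathrm itz}\iota_K^*g.$$
For each nonzero term in the definition of $\iota_K^*g$, the arguments of its exponent form a coordinate system on the ball. Changing variables and using (5.10) shows that $\iota_K^*g\in L_{K,\rm disc}$.

Apply $e^{-\mathrm itz}$ to (5.11) and let $t\to+\infty$. We obtain
$$g=\sum_{|K|=r}\mathcal W_K\iota_K^*g.$$
It remains to check that the other terms of (5.9) vanish. For $|K|>r$ we have $\iota_K^*g=0$. For $|K|<r$, the spectral measures of $L_{K,\rm disc}$ are carried by the projection of $\mathcal D_K$ to $\Sigma$. That set has dimension less than $r$, so it is $\mu$-null. Since $\iota_K^*$ intertwines spectral projections, $\Pi_K\iota_K^*g=0$. This proves (5.9).

### 5.6. End of the proof of Theorem B

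By Lemma 5.1, the map $\sum_I\mathcal W_I:\bigoplus_IL_I^+\to L_\emptyset$ is an isometry. By (5.9) it is onto. Applying $\mathcal W_I^*$ to (5.9) gives $\mathcal W_I^*=\Pi_I^+\iota_I^*$. So $\mathcal W_I=\iota_I$ on $L_I^+$. This proves (2).

At any point of a band, $\zeta(\cdot)$ is an immersion. So the elements $z\in\mathfrak z$ with all $\partial z/\partial\theta_i>0$ at that point form a nonempty open set, which contains a generic element. By (2), $\iota_I$ is isometric on the part of $L_{I,\rm disc}$ lying over a neighborhood of that point in the band. Countably many such neighborhoods cover the bands. Making them disjoint proves (3).

Finally, for each Bernstein block choose $J$ whose fixed vectors generate the block, and choose a generic $z$. A unitary Hecke isomorphism between the $J$-fixed vectors of two unitary representations generated by those vectors extends uniquely to a unitary $G$-isomorphism. Let $L^2(X_I)^+_{\rm disc}$ be the closed sum, over all blocks, of the representations generated by the corresponding components of $L_I^+$. Then
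$$L^2(X)\simeq\bigoplus_{I\subset\Delta}L^2(X_I)^+_{\rm disc}.\qquad∎$$
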